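\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\bproof}{\noindent{\bf Proof: }}
\newcommand{\eproof}{\hfill $\Box$\medskip}
\newcommand{\bremark}{\noindent{\bf Remark: }}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}

\title{Banach spaces whose twisted sums with Hilbert space split,
with an application to kernels of surjections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If $Z$ contains Tsirelson's space $T^*$ and $Z/T^*$ is superreflexive,
then $T^*$ is complemented in $Z$. Hence the reflexive space $E=T$ has the
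property (*) every twisted sum of $\ell^2$ and $E$ splits. We determine all
Orlicz and Lorentz spaces on $[0,1]$ with (*); in particular
$L(\log L)^\alpha$ has (*) if and only if $\alpha<\frac12$. The only space
with a subsymmetric basis which has (*) is $\ell^1$. The kernel of a
surjection from $\ell^1$ onto $T$ satisfies Grothendieck's theorem without
being an ${\cal L}_1$-space. The kernel of every surjection from $L^1$ onto
$c_0$ has the Dunford-Pettis property.
\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification:}
46B03, 46M18, 46E30, 46B45.

\medskip

\noindent{\bf Keywords:} Twisted sum, Tsirelson's space, Orlicz space,
Lorentz space, GT-space, Dunford-Pettis property.

\setcounter{section}{-1}

\section{Introduction}

In 1975, Enflo, Lindenstrauss and Pisier \cite{ELP} found a Banach space
$Z$ with an uncomplemented subspace $H$ such that $H$ and $Z/H$ are both
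Hilbert spaces. Kalton and Pe\l czy\'nski \cite[Section 4]{KP} later asked
which Banach spaces $E$ can never be the quotient of $Z$ by an
uncomplemented Hilbert space, that is, which $E$ have the property
\[
\mbox{(*)}\qquad\mbox{every exact sequence }\
0\to\ell^2\to Z\to E\to0\ \mbox{ of Banach spaces splits.}
\]
They proved that (*) holds exactly when the kernel of a surjection from an
${\cal L}_1$-space onto $E$ is a GT-space. (This means that all operators
from the kernel into $\ell^2$ are absolutely summing.)

The results of \cite{KP} on (*) are mostly negative. The property fails if
$E$ contains $\ell^\infty_n$ uniformly, if $E$ contains uniformly
complemented copies of $\ell^p_n$ for some $1<p<\infty$, and if $E$ is
infinite dimensional and $E^*$ has cotype 2. The positive examples given
there are the ${\cal L}_1$-spaces, by Lindenstrauss' lifting principle
\cite{L}, and the quotient of $\ell^1$ by Bourgain's uncomplemented copy of
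$\ell^1$ \cite{B}. Write $\Ext(X,Y)=0$ if every exact sequence
$0\to Y\to Z\to X\to0$ of Banach spaces splits; the general theory is
presented in \cite{CC}. We know of no earlier pair of infinite dimensional
reflexive spaces with $\Ext(X,Y)=0$.

Our main result (Theorem \ref{thm-T} and Corollary \ref{cor-T}) is that
\[
\Ext(T,X)=0\quad\mbox{and}\quad\Ext(X,T^*)=0
\quad\mbox{for every superreflexive $X$.}
\]
Here $T^*$ is the space of Tsirelson \cite{Ts} and $T$ is its dual, as
described by Figiel and Johnson \cite{FJ}. Thus a reflexive space can have
(*). Moreover, every operator into $T^*$ defined on a subspace of a
superreflexive space extends to the whole space.

Next we consider function spaces, where splitting occurs for a different
reason (Theorem \ref{thm-Lor}). We also find a new obstruction to splitting
(Proposition \ref{prop-obs}), and the two results match. This solves the
problem of Kalton and Pe\l czy\'nski for all Orlicz and Lorentz spaces on
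$[0,1]$ (Theorem \ref{thm-char}). For instance, the Zygmund space
$L(\log L)^\alpha$ has (*) if and only if $\alpha<\frac12$. The obstruction
also shows that $\ell^1$ is the only space with a subsymmetric basis which
has (*) (Theorem \ref{thm-sub}).

Returning to kernels of surjections, we obtain a subspace of $\ell^1$ which
has a reflexive quotient, is a GT-space, and is not an ${\cal L}_1$-space
(Corollary \ref{cor-ker}). The tool used for the last assertion also
answers the closing question of \cite{KP}: a subspace $X$ of $L^1$ with
$L^1/X$ isomorphic to $c_0$ always has the Dunford-Pettis property (Theorem
\ref{thm-DP}). In \cite{KP} this was proved for the kernels associated with
Sidon sets.

We do not obtain a description of (*) valid for all Banach spaces. In
particular we do not know whether Proposition \ref{prop-obs} is the only
obstruction among Banach lattices. Scalars are real throughout.

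\section{Auxiliary lemmas}

We call a map $\Omega:X\to Y$ between normed spaces {\em 0-linear} if
$\Omega(th)=t\Omega(h)$ for $t\in\R$ and
\[
\Big\|\sum\Omega(h_i)\Big\|\le\sum\|h_i\|\qquad\mbox{for every finite family
with }\sum h_i=0 .
\]
A 0-linear map is bounded on the unit ball of each finite dimensional
subspace, as one sees by expanding in a basis. Linear maps are not assumed
to be continuous unless they are called operators. The first two lemmas are
standard (cf.\ \cite{CC}).

\begin{lemma}\label{lem-HB}
Let $(v_a)$ be a family in a vector space $V$, and let $\phi_a\in\R$,
$\gamma_a>0$, $c\ge0$. Assume that $|\sum t_a\phi_a|\le c\sum|t_a|\gamma_a$
for every finitely supported $(t_a)$ with $\sum t_av_a=0$. Then there is a
linear $\lambda:V\to\R$ with $|\phi_a-\lambda(v_a)|\le c\gamma_a$ for all $a$.

In particular, for each 0-linear $\phi:X\to\R$ there is a linear $\lambda$
with $|\phi(h)-\lambda(h)|\le\|h\|$ for $h\in X$.
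\end{lemma}

\bproof By the Hahn-Banach theorem there are numbers $\phi'_a$ with
$|\phi'_a|\le c\gamma_a$ such that $\sum t_a\phi'_a=\sum t_a\phi_a$ whenever
$\sum t_av_a=0$. So $v_a\mapsto\phi_a-\phi_a'$ extends linearly to $V$.
\eproof

\begin{lemma}\label{lem-crit}
Let $E$ and $X$ be Banach spaces.
\begin{itemize}
\item[(a)] Assume that for each 0-linear $\Omega:X\to E^*$ there are a linear
$L:X\to E^*$ and a constant $K$ with $\|\Omega(h)-Lh\|\le K\|h\|$. Then
$\Ext(X,E^*)=0$. If $X$ is reflexive, then also $\Ext(E,X^*)=0$.
\item[(b)] If $E$ has (*), then there is $K$ such that for all $n$ and all
0-linear $\Omega:\ell^2_n\to E^*$ there is a linear $L:\ell^2_n\to E^*$ with
$\|\Omega(h)-Lh\|\le K\|h\|$.
\end{itemize}
\end{lemma}

\bproof (a) Let $0\to E^*\to Z\to X\to0$ be exact. Let $b$ be a bounded
homogeneous right inverse of the quotient map and let $s$ be a linear one.
Then $b-s$ is a multiple of a 0-linear map into $E^*$. If $L$ is linear and
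$b-s-L$ is bounded, then $s+L$ is a bounded linear right inverse.

Now let $X$ be reflexive and let
$0\to X^*\stackrel{j}{\to}Z\to E\to0$ be exact. The dual sequence splits, so
$j^*$ has a bounded linear right inverse $v:X\to Z^*$. The restriction of
$v^*$ to $Z$ is a left inverse of $j$.

(b) Let $Q:\ell^1(B_E)\to E$ be the map $Qt=\sum t_xx$. By
\cite[Proposition 3.1]{KP} and the open mapping theorem, there is $K_0$ such
that every contraction from $\ker Q$ into $\ell_n^2$ has an extension of norm
at most $K_0$. By Lemma \ref{lem-HB}, for $x\in B_E$ there is
$\xi_x\in\ell_n^2$ with
$|\langle\Omega(h),x\rangle-\langle h,\xi_x\rangle|\le\|h\|$ for all $h$. The
operator $ut=\sum t_x\xi_x$ is bounded on $\ell^1(B_E)$ and is a contraction
on $\ker Q$. Hence there is an operator $S:E\to\ell^2_n$ with
$\|u-SQ\|\le K_0$. Take $L=S^*$ and $K=K_0+1$. \eproof

The next lemma shows that one linear functional can be almost optimal on all
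members of a chain of subspaces.

\begin{lemma}\label{lem-nest}
Let $\phi:X\to\R$ be 0-linear and let $F_1\subset\dots\subset F_r$ be finite
dimensional subspaces of $X$. Let $A_1\subset\dots\subset A_r$, where $A_n$
is a finite $\frac12$-net in the unit sphere of $F_n$. Put
\[
\Pi_n=\Big\{t\in\R^{A_n}:\sum_at_aa=0,\ \sum_a|t_a|\le1\Big\},\qquad
c_n=\max_{t\in\Pi_n}\Big|\sum_at_a\phi(a)\Big| .
\]
Then there is a linear $\lambda:X\to\R$ such that
$|\phi(h)-\lambda(h)|\le15\|h\|$ for $h\in X$, and
$|\phi(a)-\lambda(a)|\le24c_n$ for $a\in A_n$, $n\le r$.
\end{lemma}

\bproof We have $c_1\le\dots\le c_r\le1$. By Lemma \ref{lem-HB} there are
linear functionals $\mu_n$ on $F_n$ and $\mu$ on $X$ with
$|\phi-\mu_n|\le c_n$ on $A_n$ and $|\phi-\mu|\le\|\cdot\|$ on $X$. Note also
that a linear functional on $F_n$ which is bounded by $c$ on $A_n$ extends to
a functional of norm at most $2c$ on $X$.

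Working downwards from $r$, choose $0=n_0<n_1<\dots<n_s=r$ so that
$c_{n_{i-1}}<c_{n_i}/4$ for $i\ge2$ and $c_n\ge c_{n_i}/4$ for
$n_{i-1}<n\le n_i$. We construct linear functionals $\nu_i$ on $F_{n_i}$, each
extending the previous one, with $|\phi-\nu_i|\le6c_{n_i}$ on $A_{n_i}$. Put
$\nu_1=\mu_{n_1}$. On $A_{n_{i-1}}$ we have
$|\nu_{i-1}-\mu_{n_i}|\le\frac52c_{n_i}$. So $\nu_{i-1}$ has an extension
$\nu_i$ with $\|\nu_i-\mu_{n_i}\|\le5c_{n_i}$, as required. Finally
$|\nu_s-\mu|\le7$ on $A_r$, so $\nu_s$ has an extension $\lambda$ to $X$ with
$\|\lambda-\mu\|\le14$. \eproof

\section{Twisted sums of Tsirelson's space and a superreflexive space}

In this section $E$ has a normalized 1-unconditional basis $(e_j)$, and there
is a constant $C\ge1$ such that, for every $n$,
\begin{equation}\label{eq-T}
\sum_{i=1}^n\|x_i\|\le C\Big\|\sum_{i=1}^nx_i\Big\|\quad
\mbox{if $x_1,\dots,x_n\in[e_j]_{j>n}$ have disjoint supports.}
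\end{equation}
The modified Tsirelson norm of Johnson \cite{J} satisfies (\ref{eq-T}) by its
definition. Casazza and Odell proved that it is equivalent to the norm of $T$
(see \cite[Chapter V]{CS}). Thus

\medskip
\noindent{\bf (Ts)} {\em The space $T$ is reflexive and its unit vector basis
satisfies (\ref{eq-T}).}
\medskip

We regard $E^*$ as a lattice of sequences. For $I\subset\N$ let $P_I$ be the
multiplication by $1_I$. Put $g(n)=n2^n$ and let $g_k$ be the $k$-th iterate
of $g$. We need the following well known self-improvement of (\ref{eq-T})
(cf.\ \cite{CS}).

\begin{lemma}\label{lem-max}
Let $w_1,\dots,w_m\in B_{E^*}$ be supported in $(n,\infty)$, $n\ge1$. If
$m\le n$, then $\|\max_i|w_i|\|\le C$. If $m\le g_k(n)$, then
$\|\max_i|w_i|\|\le C_k:=kC^2+C$.
\end{lemma}

\bproof Let $m\le n$. Partition $(n,\infty)$ into sets $I_1,\dots,I_m$ so
that the maximum equals $|w_i|$ on $I_i$. For $x\in E$ we get
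$\langle\max_i|w_i|,|x|\rangle\le\sum_i\|P_{I_i}x\|\le C\|x\|$. This is the
first assertion.

Applied to unit vectors it gives $\|1_{(n,2n]}\|_{E^*}\le C$ for all $n$.
Applied to the vectors $1_{(2^in,2^{i+1}n]}$, $0\le i<n$, it then gives
$\|1_{(n,g(n)]}\|_{E^*}\le C^2$. Hence $\|1_{(n,g_k(n)]}\|_{E^*}\le kC^2$. If
$m\le g_k(n)$, the part of $\max_i|w_i|$ in $(n,g_k(n)]$ therefore has norm at
most $kC^2$. The remaining part has norm at most $C$ by the first assertion.
\eproof

\begin{theorem}\label{thm-T}
If $E$ satisfies (\ref{eq-T}), then $\Ext(X,E^*)=0$ and $\Ext(E,X)=0$ for
every superreflexive Banach space $X$.
\end{theorem}

\bproof Since superreflexivity is self-dual, it is enough to verify the
assumption of Lemma \ref{lem-crit} (a). By Enflo's theorem \cite{E} we may
assume that $X$ is uniformly convex. Put $\varepsilon=1/(4C)$ and choose
$0<\delta\le\varepsilon$ so that, for $u,v\in X$ and $0\le\rho\le1$,
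\begin{equation}\label{eq-uc}
\|u\|,\|v\|\le\rho+2\delta\ \mbox{ and }\ \|u+v\|\ge2\rho\quad\mbox{imply}\quad
\|u-v\|\le\varepsilon .
\end{equation}
Let $\Omega:X\to E^*$ be 0-linear. Its coordinates $\Omega_j:X\to\R$ are
0-linear too.

We construct by induction linear functionals $\lambda_n$ on $X$, closed
subspaces $X=X_0\supset X_1\supset\cdots$ and finite sets $S_n,A_n\subset X$.
We write $R_j=\Omega_j-\lambda_j$ and $R(h)=(R_j(h))_{j\ge1}$. Since the
$\lambda_j$ are linear,
\begin{equation}\label{eq-R}
\sum R(h_i)=\sum\Omega(h_i)\quad\mbox{whenever }\sum h_i=0 .
\end{equation}
The $n$-th step consists of three choices.

First, let $\lambda_n$ be given by Lemma \ref{lem-nest} for $\phi=\Omega_n$
and the sets $A_1,\dots,A_{n-1}$. (For $n=1$ use Lemma \ref{lem-HB}.) Thus
\begin{equation}\label{eq-one}
|R_n(h)|\le15\|h\|\quad\mbox{for $h\in X$.}
\end{equation}

Second, take a $\frac12$-net with at most $5^n$ elements in the unit sphere of
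$[e_j]_{j\le n}$. For $x$ in this net the function
$h\mapsto\sum_{j\le n}x_jR_j(h)$ is 0-linear, so it differs by at most $\|h\|$
from a linear functional $\mu_x$. This functional is continuous by
(\ref{eq-one}). Let $X_n$ be the intersection of $X_{n-1}$ with the kernels of
all the $\mu_x$. Then $\dim X/X_n\le5^{n+1}$ and
\begin{equation}\label{eq-low}
\|P_{[1,n]}R(h)\|\le2\|h\|\quad\mbox{for $h\in X_n$.}
\end{equation}

Third, take a $\delta$-net with at most $(3/\delta)^{5^{n+1}}$ elements in the
unit ball of $X/X_n$. Let $S_n\subset B_X$ consist of their representatives of
minimal norm. Let $F_n$ be the span of $S_1\cup\dots\cup S_n$. Let $A_n$ be
the union of $A_{n-1}$, of the normalized non-zero elements of $S_n$, and of a
$\frac12$-net with at most $5^{\dim F_n}$ elements in the unit sphere of $F_n$.
This completes the step.

The number $3^{|A_n|}$ is bounded by a four times iterated exponential of
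$cn$, where $c$ depends only on $\delta$. So there is $k=k(\delta)$ with
$3^{|A_n|}\le g_k(n)$ for all $n$. The polytope $\Pi_n$ of Lemma
\ref{lem-nest} has at most $3^{|A_n|}$ extreme points, because an extreme point
is determined by the signs of its coordinates. For each extreme point $t$ the
vector $w_t=\sum_at_a\Omega(a)$ lies in $B_{E^*}$. By the choice of $\lambda_j$,
\[
|R_j(a)|\le24\max_t|w_t(j)|\quad\mbox{for $a\in A_n$ and $j>n$.}
\]
Lemma \ref{lem-max} now yields
\begin{equation}\label{eq-up}
\|P_{(n,\infty)}R(r)\|\le24C_k\quad\mbox{for $r\in S_n$.}
\end{equation}

Fix $N$ and put $M=\sup\{\|P_{[1,N]}R(h)\|:h\in B_X\}$. By (\ref{eq-one}), $M$
is finite. We shall bound it independently of $N$.

Let $h\in B_X$. The numbers $\rho_n=\dist(h,X_n)$ are non-decreasing and lie in
$[0,1]$. Put $m=\lfloor1/\delta\rfloor+1$. We can partition $[1,N]$ into at most
$m$ intervals $[n,n']$, each with $\rho_{n'}\le\rho_n+\delta$. Consider one of
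them. Choose $v\in h+X_{n'}$ with $\|v\|=\rho_{n'}$, and $r\in S_n$ with
$\dist(h-r,X_n)\le\delta$. Then $\|r\|=\dist(r,X_n)\le\rho_n+\delta$, and there
is $u\in h+X_n$ with $\|u-r\|\le\delta$. Both $u$ and $v$ lie in $h+X_n$, so
$\|u+v\|\ge2\rho_n$. Both have norm at most $\rho_n+2\delta$. By (\ref{eq-uc}),
$\|v-r\|\le2\varepsilon$.

Write $h=r+(v-r)+(h-v)$. By (\ref{eq-R}),
\[
\|R(h)-R(r)-R(v-r)-R(h-v)\|\le1+1+2\varepsilon+2\le5 .
\]
On the interval $(n,n']$ we estimate $R(r)$ by (\ref{eq-up}) and $R(v-r)$ by the
definition of $M$. We estimate $R(h-v)$ by (\ref{eq-low}), which applies because
$h-v\in X_{n'}$. The result is
\[
\|P_{(n,n']}R(h)\|\le24C_k+2\varepsilon M+4+5 .
\]

It remains to add up the intervals. The first $m$ coordinates of $R(h)$ and the
coordinates at the left endpoints contribute at most $30m$, by (\ref{eq-one}).
What is left is a sum of at most $m$ disjoint vectors supported in $(m,\infty)$.
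By the first part of Lemma \ref{lem-max},
\[
\|P_{[1,N]}R(h)\|\le30m+C(24C_k+9+2\varepsilon M).
\]
Since $2\varepsilon C=\frac12$, taking the supremum over $h$ gives
$M\le K:=60m+2C(24C_k+9)$.

As $N$ was arbitrary, $R(h)\in E^*$ and $\|R(h)\|\le K\|h\|$ for all $h$. Thus
$Lh=(\lambda_j(h))_j=\Omega(h)-R(h)$ is the required linear map into $E^*$.
\eproof

\begin{corollary}\label{cor-T}
\begin{itemize}
\item[(i)] $\Ext(T,X)=0$ and $\Ext(X,T^*)=0$ for every superreflexive $X$. In
particular the reflexive space $T$ has (*).
\item[(ii)] Let $Z_0$ be a closed subspace of a Banach space $Z$ such that
$Z/Z_0$ is superreflexive. Then every operator from $Z_0$ into $T^*$ extends to
an operator from $Z$ into $T^*$.
\end{itemize}
\end{corollary}

\bproof (i) follows from (Ts) and Theorem \ref{thm-T}. For (ii), the push-out
construction \cite[Lemma 1.2]{KP} extends the operator to an operator from $Z$
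into a space $Z_1\supset T^*$ with $Z_1/T^*$ isomorphic to $Z/Z_0$. By (i) there
is a projection from $Z_1$ onto $T^*$. \eproof

\bremark A GT-space with an unconditional basis is isomorphic to $\ell^1$
\cite{LP}. So (*) does not imply that $E$ is a GT-space. Nor does it imply that
$E$ contains $\ell^1$ or has the Dunford-Pettis property.

\section{Lorentz spaces whose twisted sums split}\label{sec-Lor}

Let $\phi\not\equiv0$ be a non-decreasing concave function on $[0,1]$ with
$\phi(0)=\phi(0+)=0$. The Lorentz space $\Lambda_\phi$ on $[0,1]$ has the norm
\[
\|y\|=\int_0^\infty\phi(|\{|y|>t\}|)\,dt=\int_0^1y^*(t)\phi'(t)\,dt ,
\]
where $y^*$ is the decreasing rearrangement of $|y|$. The simple functions are
dense in it. Put $\psi(s)=e^s\phi(e^{-s})$ for $s\ge0$. Since $\phi(t)$ is
non-decreasing and $\phi(t)/t$ is non-increasing,
\begin{equation}\label{eq-psi}
\psi(s)\le\psi(s+v)\le e^v\psi(s)\quad\mbox{for $s,v\ge0$.}
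\end{equation}
We consider the growth condition
\begin{equation}\label{eq-gr}
\psi(\tau s)\le C\tau^\alpha\psi(s)\quad\mbox{for $s,\tau\ge1$.}
\end{equation}

\begin{theorem}\label{thm-Lor}
Let $X$ have type $p\in(1,2]$. Assume that $E=\Lambda_\phi$ satisfies
(\ref{eq-gr}) with $0\le\alpha<1-1/p$. Then $\Ext(X,E^*)=0$. If $X$ is
reflexive, then also $\Ext(E,X^*)=0$.
\end{theorem}

The proof combines a sampling argument, in the spirit of Maurey's empirical
method \cite{Pi}, with the description of $E$ as an extrapolation space (cf.\
\cite{JM}). We first fix some notation. We may assume that $C\ge2$. Let $q\ge2$
and let $q'$ be the conjugate exponent. By (\ref{eq-gr}),
\[
\phi'(t)\le\psi(\log(1/t))\le C\psi(q)\big(1+q^{-1}\log(1/t)\big).
\]
Since $\|\log(1/t)\|_q\le q$, H\"older's inequality gives
\begin{equation}\label{eq-ext}
\|y\|_E\le2C\psi(q)\|y\|_{q'} .
\end{equation}
Let $K_p$ be the type $p$ constant of $X$. Choose $0<\theta<1$ with
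$\alpha<(1-\theta)(1-1/p)$. Then choose an integer $D$ so large that
\[
\eta=2K_pD^{1/p-1}\quad\mbox{and}\quad\beta=C(2D/\theta)^\alpha
\quad\mbox{satisfy}\quad\beta\eta^{1-\theta}\le\tfrac12 .
\]

Fix a 0-linear map $\Omega:X\to E^*$. By a {\em system} we mean a finite family
${\cal C}=(y_a,h_a)$, where the $y_a\ge0$ are simple functions and $h_a\in X$.
Put
\[
\partial{\cal C}=\sum y_ah_a\in L^1(X),\qquad
\Psi({\cal C})=\sum\langle\Omega(h_a),y_a\rangle,\qquad
|{\cal C}|_q=\sum\|y_a\|_{q'}\|h_a\| .
\]
Clearly $\|\partial{\cal C}\|_1\le|{\cal C}|_q$.

\begin{lemma}\label{lem-samp}
Let $q\ge2$ and $\tilde q\ge2Dq/\theta$. For each system ${\cal C}$ there is a
system $\widetilde{\cal C}$, whose vectors lie in the span of those of
${\cal C}$, such that $\partial\widetilde{\cal C}=\partial{\cal C}$ and
\[
|\Psi({\cal C})-\Psi(\widetilde{\cal C})|\le4C\psi(\tilde q)|{\cal C}|_q,\qquad
|\widetilde{\cal C}|_{\tilde q}\le\eta^{1-\theta}|{\cal C}|_q
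+\eta^{-\theta}\|\partial{\cal C}\|_1 .
\]
\end{lemma}

\bproof Put $r=q'$. By homogeneity we may assume that $\|h_a\|=1$ and
$y_a=p_af_a$, where $\|f_a\|_r=1$, $p_a>0$ and $\sum p_a=1$. Let $F=\sum y_a$.
All quotients below are taken on the set $\{F>0\}$. The new system is indexed by
the $D$-tuples $b=(a_1,\dots,a_D)$:
\[
y_b=F\prod_{i=1}^D\frac{y_{a_i}}F,\qquad h_b=\frac1D\sum_{i=1}^Dh_{a_i}.
\]
For fixed $i$ and $a$, the sum of the $y_b$ with $a_i=a$ equals $y_a$. Therefore
\begin{equation}\label{eq-same}
\partial\widetilde{\cal C}=\partial{\cal C}\quad\mbox{and}\quad
\Psi({\cal C})=\sum_b\Big\langle\frac1D\sum_i\Omega(h_{a_i}),y_b\Big\rangle .
\end{equation}

Put $\rho=1+(r-1)/(2D)$, so that $\rho'\le2Dq$. We claim that
\begin{equation}\label{eq-rho}
\sum_b\|y_b\|_\rho\le1 .
\end{equation}
Let $\E$ denote the average over $a$ with the weights $p_a$. Since
$\E(f_a/F)=1$, H\"older's inequality gives
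$\E(f_a/F)^\rho\le(\E(f_a/F)^r)^{1/(2D)}$. By the inequalities of Jensen and of
Cauchy and Schwarz,
\[
\Big(\sum_b\|y_b\|_\rho\Big)^\rho
\le\int F^\rho\big(\E(f_a/F)^\rho\big)^D
\le\int F^{\rho-r/2}(\E f_a^r)^{1/2}
\le\Big(\int F^{2\rho-r}\Big)^{1/2}.
\]
The last integral is at most 1, because $0<2\rho-r\le1$ and $\int F\le1$. This
proves (\ref{eq-rho}).

As $\Omega$ is 0-linear, (\ref{eq-same}) gives
$|\Psi({\cal C})-\Psi(\widetilde{\cal C})|\le2\sum_b\|y_b\|_E$. The first
estimate now follows from (\ref{eq-ext}) and (\ref{eq-rho}).

At a fixed point $t$ the numbers $y_b(t)/F(t)$ form the law of $D$ independent
samples from the distribution $(y_a(t)/F(t))_a$. The mean of $h_a$ under this
distribution is $\partial{\cal C}(t)/F(t)$. By symmetrization and the type
inequality, the expected distance from $h_b$ to this mean is at most $\eta$.
Multiplying by $F(t)$ and integrating, we get
$\sum_b\|y_b\|_1\|h_b\|\le\|\partial{\cal C}\|_1+\eta$. Since
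$\tilde q\ge\rho'/\theta$, we have
$\|y\|_{\tilde q'}\le\|y\|_1^{1-\theta}\|y\|_\rho^\theta$. Using (\ref{eq-rho})
and $\|h_b\|\le1$ we conclude that
\[
|\widetilde{\cal C}|_{\tilde q}\le(\|\partial{\cal C}\|_1+\eta)^{1-\theta}
\le\eta^{-\theta}(\|\partial{\cal C}\|_1+\eta).
\]
\eproof

\noindent{\bf Proof of Theorem \ref{thm-Lor}.} We verify the assumption of Lemma
\ref{lem-crit} (a). If $\psi$ is bounded, then $E^*=L^\infty$ is injective and
there is nothing to prove in the first assertion; the second follows by duality
as in that lemma. So let $\psi$ be unbounded. By (\ref{eq-gr}) and the continuity
of $\psi$ we can choose $2=q_0<q_1<\cdots$ with
\[
q_{k+1}\ge2Dq_k/\theta\quad\mbox{and}\quad\psi(q_k)=\beta^k\psi(2).
\]
Below, $K_1,K_2,\dots$ depend only on $\phi$ and $X$. We claim that every system
${\cal C}=(1_{A_a},h_a)$ with $\partial{\cal C}=0$ satisfies
\begin{equation}\label{eq-null}
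|\Psi({\cal C})|\le K_1\sum_a\phi(|A_a|)\|h_a\| .
\end{equation}

Let ${\cal C}_k$ consist of those pairs for which $k$ is the least index with
$q_k\ge s_a:=\log(1/|A_a|)$. For such a pair $\|1_{A_a}\|_{q_k'}\le e|A_a|$ and
$\psi(q_k)\le\max(\beta,e^2)\psi(s_a)$. So the numbers $u_k=|{\cal C}_k|_{q_k}$
satisfy
\[
\sum_k\beta^ku_k\le K_2\sum_a\phi(|A_a|)\|h_a\| .
\]
Put ${\cal D}_0={\cal C}_0$. Let ${\cal D}_{k+1}$ be the union of
${\cal C}_{k+1}$ and of the system $\widetilde{\cal D}_k$ given by Lemma
\ref{lem-samp} with $q=q_k$, $\tilde q=q_{k+1}$. Then
$\partial{\cal D}_k=-\sum_{l>k}\partial{\cal C}_l$. Hence the numbers
$v_k=|{\cal D}_k|_{q_k}$ satisfy
\[
v_{k+1}\le\eta^{1-\theta}v_k+\eta^{-\theta}\sum_{l>k}u_l+u_{k+1}.
\]
Only finitely many $u_l$ are non-zero and $\beta\eta^{1-\theta}\le\frac12$, so
$\sum\beta^kv_k$ converges. Multiply the last inequality by $\beta^{k+1}$ and sum
over $k$. As $\beta\ge2$, we obtain
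\[
\sum_k\beta^kv_k\le2(1+2\eta^{-\theta})\sum_k\beta^ku_k .
\]
By Lemma \ref{lem-samp}, for all large $k$,
\[
|\Psi({\cal C})-\Psi({\cal D}_k)|\le4C\psi(2)\sum_l\beta^{l+1}v_l .
\]
The vectors of all the ${\cal D}_k$ lie in one finite dimensional space, on whose
unit ball $\Omega$ is bounded. By (\ref{eq-ext}), $|\Psi({\cal D}_k)|$ is thus at
most a fixed multiple of $\beta^kv_k$, and so it tends to 0. This proves
(\ref{eq-null}).

By (\ref{eq-null}) and Lemma \ref{lem-HB}, there is a linear functional $\lambda$
on the simple $X$-valued functions such that
\[
|\langle\Omega(h),1_A\rangle-\lambda(1_Ah)|\le K_1\phi(|A|)\|h\|
\]
for all $A$ and $h$. Decomposing $y^+$ and $y^-$ along their level sets, we get
$|\langle\Omega(h),y\rangle-\lambda(yh)|\le2K_1\|y\|_E\|h\|$ for simple $y$. So
$y\mapsto\lambda(yh)$ extends to an element $Lh$ of $E^*$. The map $L$ is linear
and $\|\Omega(h)-Lh\|\le2K_1\|h\|$. \eproof

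\section{An obstruction to splitting}

A vector is {\em $m$-sparse} if it has at most $m$ non-zero coordinates. The
following criterion is based on a truncation of the map of Kalton and Peck
\cite{KPc}.

\begin{proposition}\label{prop-obs}
Let $E$ be a Banach space and $C>0$. Assume that for every $m$ there are integers
$d$ and $P\ge md^2$, vectors $x_1,\dots,x_P\in B_E$ lying in a $d$-dimensional
subspace, and $w_1,\dots,w_P\in E^*$ such that $w_i(x_i)\ge1$ and
\begin{equation}\label{eq-sp}
\Big\|\sum c_iw_i\Big\|\le C\|c\|_2\quad\mbox{for all $m$-sparse $c\in\R^P$.}
\end{equation}
Then $E$ fails (*).
\end{proposition}

\bproof Arrange the coordinates of an arbitrary $c\in\R^P$ in decreasing order of
modulus and split them into blocks of length $m$. The $\ell^2$-norm of each block
after the first is at most $m^{-1/2}$ times the $\ell^1$-norm of the preceding
one. Hence
\begin{equation}\label{eq-sp2}
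\Big\|\sum c_iw_i\Big\|\le C\big(\|c\|_2+m^{-1/2}\|c\|_1\big).
\end{equation}
For $h\in\ell^2_P$ put
\[
\kappa(h)_i=h_i\log^+\big(\sqrt m\,|h_i|/\|h\|_2\big),\qquad
\Omega(h)=\sum_i\kappa(h)_iw_i ,
\]
with $\kappa(0)=0$. Writing $\Lambda=\log\sqrt m$ we have
$\|\kappa(h)\|_2\le\Lambda\|h\|_2$ and $\|\kappa(h)\|_1\le\sqrt m\|h\|_2$.

We check that $\Omega/(3C)$ is 0-linear. By homogeneity it suffices to show that
$\|\E\,\Omega(h)\|\le3C$ for each finitely valued random unit vector $h$ with
$\E h=0$. Put $\sigma_i^2=\E h_i^2$. We may subtract the term
$\E h_i\log^+(\sqrt m\sigma_i)=0$. Since $t|\log t|\le t^2+1$, we get for
$\sigma_i>0$
\[
|\E\kappa(h)_i|\le\E\,|h_i|\,\big|\log(|h_i|/\sigma_i)\big|\le2\sigma_i .
\]
Thus $\|\E\kappa(h)\|_2\le2$. Also $\|\E\kappa(h)\|_1\le\sqrt m$, and
(\ref{eq-sp2}) gives the claim.

Suppose that $E$ has (*). By Lemma \ref{lem-crit} (b) there is a linear $L$ with
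$\|\Omega(h)-Lh\|\le3CK\|h\|_2$, where $K$ does not depend on $m$. Then
$\|L\|\le C(\Lambda+1)+3CK$. For the unit vectors $e_i$ we have
$\Omega(e_i)=\Lambda w_i$, so $\langle Le_i,x_i\rangle\ge\Lambda-3CK$. Expand
$x_i=\sum_{k\le d}t_{ik}b_k$ in an Auerbach basis, so that $\|b_k\|=1$ and
$|t_{ik}|\le1$. Then
\[
P(\Lambda-3CK)\le\sum_{k\le d}\Big\langle L\Big(\sum_it_{ik}e_i\Big),b_k\Big\rangle
\le d\sqrt P\,\|L\| .
\]
Hence $\Lambda-3CK\le m^{-1/2}(C(\Lambda+1)+3CK)$, which is false for large $m$.
\eproof

To apply the criterion we need many almost independent functions on a small
probability space.

\begin{lemma}\label{lem-ind}
Let either $\sigma\ge1$ and $\varrho=e^{-\sigma}$, or $\sigma=\varrho=1$. For every
$m$ there are $N$ and $mN^2$ functions $\xi_i$ on the uniform probability space
with $N$ points, with values in $\{0,\pm1\}$, such that $\E|\xi_i|\ge\varrho/2$ and
the following holds. If $c$ is $m$-sparse, $\|c\|_2=1$ and $S=\sum c_i\xi_i$, then
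\[
|S|\le\sqrt m,\qquad\E S^2\le2\varrho,\qquad\E\exp(\sigma S^2/16)\le3 .
\]
\end{lemma}

\bproof Let $\zeta$ be a symmetric $\{0,\pm1\}$-valued variable with
$\E|\zeta|=\varrho$. Choose all values of all the $\xi_i$ as independent copies of
$\zeta$. For $m$ given indices and $m$ given values, consider the proportion of
points where these $\xi_i$ take these values. By Hoeffding's inequality it is
within a factor 2 of its expectation, except with probability $2e^{-\gamma N}$,
where $\gamma=\gamma(m,\varrho)>0$. There are only polynomially many such events,
so for large $N$ some choice is good for all of them.

It now suffices to prove that $\E S^2=\varrho$, which is clear, and that
$\E\exp(\sigma S^2/16)\le\sqrt2$, when the $\xi_i$ are independent copies of
$\zeta$. We have
\[
\E e^{t\zeta}=1+\varrho(\cosh t-1)\le e^{2t^2/\sigma}.
\]
This is clear if $\varrho=1$. If $\varrho=e^{-\sigma}$, use $\cosh t\le e^{|t|}$
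for $|t|\ge\sigma/2$, and $\cosh t-1\le\frac12t^2e^{|t|}$ for $|t|\le\sigma/2$.
Hence $\E e^{tS}\le e^{2t^2/\sigma}$. Substitute $t=G\sqrt{\sigma/8}$, where $G$ is
a standard Gaussian variable, and integrate in $G$. \eproof

By an Orlicz space we mean the space $L_M$ on $[0,1]$ with the Luxemburg norm,
where $M$ is a finite convex function vanishing only at 0.

\begin{theorem}\label{thm-char}
Let $E$ be a Lorentz space $\Lambda_\phi$ or an Orlicz space on $[0,1]$. Put
$\psi(s)=e^s\|1_{[0,e^{-s}]}\|_E$. Then the following conditions are equivalent.
\begin{itemize}
\item[(i)] Every twisted sum of $\ell^2$ and $E$ splits, that is, $E$ has (*).
\item[(ii)] There are $C$ and $\alpha<\frac12$ such that
$\psi(\tau s)\le C\tau^\alpha\psi(s)$ for all $s,\tau\ge1$.
\end{itemize}
\end{theorem}

\bproof In both cases (\ref{eq-psi}) holds. We first note that, for measurable
functions $w$ and $u\ge0$,
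\begin{equation}\label{eq-mod}
|w|\le\psi(u)\ \mbox{ and }\int_{\{w\ne0\}}e^u\le K\quad\mbox{imply}\quad
\|w\|_{E^*}\le1+K .
\end{equation}
In the Lorentz case let $|A|=e^{-s}$. By (\ref{eq-psi}),
$\psi(u)\le\psi(s)(1+e^{u-s})$. So $\int_A|w|\le(1+K)\phi(|A|)$, which gives
(\ref{eq-mod}). In the Orlicz case $\psi(u)=M(x)/x$, where $M(x)=e^u$. Since
$M(x)/x$ is non-decreasing, $\psi(u)|y|\le e^u+M(|y|)$, and (\ref{eq-mod}) follows.

(ii) $\Rightarrow$ (i). For Lorentz spaces apply Theorem \ref{thm-Lor} with
$X=\ell^2$. An Orlicz space satisfying (ii) is a Lorentz space (cf.\ \cite{Lo}).
Indeed, let $\phi$ be the least concave majorant of $t\mapsto\|1_{[0,t]}\|_E$; it
is at most twice this function. Then $\Lambda_\phi\subset E$. By (ii) and
(\ref{eq-psi}), $\phi'(t)\le C'\psi(\frac12\log(1/t))$. Hence $\phi'\in E^*$ by
(\ref{eq-mod}), and so $E\subset\Lambda_\phi$.

(i) $\Rightarrow$ (ii). Assume that (ii) fails. We verify the assumption of
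Proposition \ref{prop-obs}, distinguishing two cases. In each of them we realize
the functions of Lemma \ref{lem-ind} on an interval divided into $N$ equal parts.
We take $d=N$, $P=mN^2$ and $x_i=\xi_i/\|\xi_i\|_E$. The letter $S$ has the same
meaning as in that lemma.

{\em Case 1: for every $m$ there is $s\ge0$ such that $\psi(s+v)\ge\sqrt v\,\psi(s)$
for $1\le v\le m$.} Use Lemma \ref{lem-ind} with $\varrho=1$ on the interval
$[0,e^{-s}]$, and put $w_i=\psi(s)\xi_i$. Then $w_i(x_i)=1$. With $u=s+S^2/16$ we
have $\psi(s)|S|/4\le\psi(u)$, and the integral of $e^u$ over the interval is at
most 3. By (\ref{eq-mod}), the estimate (\ref{eq-sp}) holds with the constant 16.

{\em Case 2: there is $m_0$ such that for each $s\ge0$ some $v\in[1,m_0]$ satisfies
$\psi(s+v)<\sqrt v\,\psi(s)$.} Since $\sqrt v\le e^{v/2}$, iteration gives
\begin{equation}\label{eq-half}
\psi(s+v)\le C_0e^{v/2}\psi(s)\quad\mbox{for all $s,v\ge0$,}
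\end{equation}
where $C_0=2e^{m_0/2}$. Next, for every $m$ there is $\sigma\ge1$ with
\begin{equation}\label{eq-sig}
\psi(\tau\sigma)\ge\tfrac12\sqrt\tau\,\psi(\sigma)\quad\mbox{for $1\le\tau\le m$.}
\end{equation}
Otherwise there would be $m$ such that for each $\sigma\ge1$ some $\tau\le m$,
necessarily with $\tau>4$, satisfies
\[
\psi(\tau\sigma)<\tfrac12\sqrt\tau\,\psi(\sigma)\le\tau^\alpha\psi(\sigma),
\qquad\alpha=\frac12-\frac{\log2}{\log m}.
\]
Iterating this we would get (ii) with $C=m^\alpha$.

Given $m$, take $\sigma$ as in (\ref{eq-sig}) and use Lemma \ref{lem-ind} with
$\varrho=e^{-\sigma}$ on $[0,1]$. Put $w_i=2\psi(\sigma)\xi_i$. The support of
$\xi_i$ has measure at least $e^{-\sigma}/2$, so $w_i(x_i)\ge1$ by (\ref{eq-psi}).
Let $t=|S|/4$. Define $u=\sigma t^2$ where $t\ge1$, and
$u=\max(0,\sigma+2\log t)$ where $t<1$. By (\ref{eq-sig}) in the first case and by
(\ref{eq-half}) in the second, $t\psi(\sigma)\le C_0\psi(u)$. Moreover
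\[
\int e^u\le\int e^{\sigma S^2/16}+1+e^\sigma\int S^2/16\le5 .
\]
By (\ref{eq-mod}), the estimate (\ref{eq-sp}) holds with the constant $48C_0$.
\eproof

\begin{corollary}\label{cor-Z}
For $\alpha\ge0$ the space $L(\log L)^\alpha$ has (*) if and only if
$\alpha<\frac12$.
\end{corollary}

\bproof Here $\psi(s)$ is equivalent to $(1+s)^\alpha$. \eproof

\bremark The negative half of Corollary \ref{cor-Z} also follows from
\cite[Corollary 4.1]{KP}, because for $\alpha\ge\frac12$ the Rademacher functions
span a complemented subspace (\cite{RS}; \cite[II, Theorem 2.b.4]{LT}).

\medskip

For sequence spaces the answer is quite different. The next theorem includes the
case $E=c_0$ treated in \cite{KP}.

\begin{theorem}\label{thm-sub}
A Banach space $E$ with a subsymmetric basis has (*) if and only if the basis is
equivalent to the unit vector basis of $\ell^1$.
\end{theorem}

\bproof The space $\ell^1$ is projective, so it has (*). For the converse, renorm
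$E$ so that the basis is normalized, 1-unconditional and isometrically equivalent
to its subsequences. For a set $A$ with $n$ elements put $\phi(n)=\|1_A\|_E$ and
$\chi(n)=\|1_A\|_{E^*}$. Then $\phi(n)\chi(n)\le2n$ (\cite[I, Section 3.a]{LT}).
Assume that the basis is not equivalent to that of $\ell^1$, so that
$\chi(n)\to\infty$. We apply Proposition \ref{prop-obs}, using the inequality
\[
\|w\|_{E^*}\le\int_0^\infty\chi(|\{|w|>t\}|)\,dt .
\]

{\em Case 1: for every $m$ there are arbitrarily large $n$ with
$\chi(kn)\le2k^{1/4}\chi(n)$ for all $k\le m$.} Take such an $n\ge\max(m,5)$ with
$\chi(n)\ge2m^{5/2}$, and a prime $p\ge n$. Identify $d=np$ coordinates with
$\{1,\dots,n\}\times{\mathbb F}_p$. Let the sets $A_i$ be the graphs of the
polynomials of degree at most 4 over ${\mathbb F}_p$. There are $P=p^5\ge md^2$ of
them. Each has $n$ points, and two of them have at most 4 points in common. Put
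$x_i=1_{A_i}/\phi(n)$ and $w_i=2\cdot1_{A_i}/\chi(n)$, so that $w_i(x_i)\ge1$.

Let $c$ be $m$-sparse with $\|c\|_2=1$. Off a set of at most $2m^2$ points the sets
$A_i$ with $c_i\ne0$ are disjoint. On that set $|\sum c_i1_{A_i}|\le\sqrt m$. Also
$|c_i|>t$ for at most $\min(m,t^{-2})$ indices $i$. Hence
\[
\Big\|\sum c_i1_{A_i}\Big\|_{E^*}\le2m^{5/2}+2\chi(n)\int_0^1t^{-1/2}dt\le5\chi(n).
\]
So (\ref{eq-sp}) holds with the constant 10.

{\em Case 2: there are $m_0$ and $n_0$ such that for each $n\ge n_0$ some $k\le m_0$
satisfies $\chi(kn)>2k^{1/4}\chi(n)$.} By iteration there is $C_0$ with
$\chi(n)\le C_0(n/N)^{1/4}\chi(N)$ for all $n\le N$. Given $m$, use Lemma
\ref{lem-ind} with $\varrho=1$ on the first $N$ coordinates. Put
$x_i=\xi_i/\phi(N)$ and $w_i=2\xi_i/\chi(N)$, so that $w_i(x_i)\ge1$. The set
$\{|S|>t\}$ has at most $3Ne^{-t^2/16}$ points. Therefore
\[
\|S\|_{E^*}\le C_0\chi(N)\int_0^\infty\big(3e^{-t^2/16}\big)^{1/4}dt ,
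\]
and (\ref{eq-sp}) holds with a constant independent of $m$. \eproof

\section{An application to kernels of surjections}

We shall use two theorems, due to Kalton \cite{K2} and to Kalton and Roberts
\cite{KR} respectively.

\medskip
\noindent{\bf (K)} {\em Let $W$ be a subspace of a separable Banach space $Z$, with
$W$ isomorphic to $\ell^1$. Let $\Delta$ be a compact metric space. Then every
operator from $W$ into $C(\Delta)$ extends to $Z$.}

\medskip
\noindent{\bf (KR)} {\em Let $G$ be a real function on an algebra of sets with
$G(\emptyset)=0$ and $|G(A\cup B)-G(A)-G(B)|\le\varepsilon$ for disjoint $A,B$. Then
$G$ differs by at most $45\varepsilon$ from an additive function.}
\medskip

For $Z=\ell^1$ the next proposition is closely related to the results of \cite{K1}.
The use of Baire category to make an asymptotically additive map nearly additive is
borrowed from the theory of liftings of quotient Boolean algebras (cf.\ \cite{F}).

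\begin{proposition}\label{prop-lift}
Let $W$ be a subspace of a Banach space $Z$, with $W$ isomorphic to $\ell^1$. Then
every weakly null sequence in $Z/W$ is the image of a weakly null sequence in $Z$.
\end{proposition}

\bproof Let $(z_n)$ be a bounded sequence whose image in $Z/W$ is weakly null. We may
assume that $Z$ is separable. Identify $W$ with $\ell^1$. Let $\Delta$ be the set of
all subsets of $\N$ with the product topology. Each $w\in W$ defines a continuous
function $w(A)=\sum_{j\in A}w_j$ on $\Delta$. By (K) this map extends to an operator
$J:Z\to C(\Delta)$. Put $F_n=Jz_n$ and $z_A^*=J^*\delta_A$.

The functionals $z^*_A$ together with $W^\perp$ span a norm dense subspace of $Z^*$.
So it suffices to find a bounded sequence $(w_n)$ in $W$ with
\begin{equation}\label{eq-goal}
F_n(A)-w_n(A)\to0\quad\mbox{for every $A\subset\N$;}
\end{equation}
then $(z_n-w_n)$ is weakly null. For disjoint $A,B$ we have
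$z^*_{A\cup B}-z_A^*-z_B^*\in W^\perp$, whence
\begin{equation}\label{eq-Phi}
\Phi_n(A,B):=F_n(A\cup B)-F_n(A)-F_n(B)\to0 .
\end{equation}

Fix $\varepsilon>0$. Apply Baire's theorem in the compact space of disjoint pairs. We
obtain $k$, $n_0$ and disjoint $A_0,B_0\subset[1,k]$ such that
$|\Phi_n(A_0\cup A,B_0\cup B)|\le\varepsilon$ for $n\ge n_0$ and all disjoint
$A,B\subset(k,\infty)$. For $A\subset(k,\infty)$ put
\[
G_n(A)=F_n(A_0\cup B_0\cup A)-F_n(A_0\cup B_0).
\]
For disjoint $A,B$ the number $G_n(A\cup B)-G_n(A)-G_n(B)$ equals
\[
\Phi_n(A_0\cup A,B_0\cup B)-\Phi_n(A_0\cup A,B_0)-\Phi_n(A_0,B_0\cup B)+\Phi_n(A_0,B_0).
\]
So its modulus is at most $4\varepsilon$ when $n\ge n_0$. By continuity there is
$N=N(n)$ with $|G_n(A)-G_n(A\cap[1,N])|\le\varepsilon$ for all $A$. Applying (KR) to
the subsets of $(k,N]$ we find $v_n\in\ell^1$, supported there, with
$|G_n(A)-v_n(A)|\le181\varepsilon$ for all $A\subset(k,\infty)$. Put
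$w_n^\varepsilon=v_n+\sum_{j\le k}F_n(\{j\})e_j$ for $n\ge n_0$, and
$w_n^\varepsilon=0$ for $n<n_0$. This is a bounded sequence, and by (\ref{eq-Phi})
\begin{equation}\label{eq-eps}
\limsup_n|F_n(A)-w^\varepsilon_n(A)|\le181\varepsilon\quad\mbox{for every $A\subset\N$.}
\end{equation}

Next, if $d_n\in\ell^1$ and $\limsup_n|d_n(A)|<c$ for all $A$, then
$\limsup_n\|d_n\|_1\le6c$. Indeed, Baire's theorem gives $l$ such that
$|d_n(A)|\le2c$ for all $A\subset(l,\infty)$ and all large $n$. For large $n$ we also
have $|d_n(A)|\le c$ for all $A\subset[1,l]$.

By this remark and (\ref{eq-eps}), the classes of the sequences $(w_n^\varepsilon)_n$
satisfy the Cauchy condition in the Banach space $\ell^\infty(W)/c_0(W)$ as
$\varepsilon\to0$. Any representative $(w_n)$ of their limit satisfies
(\ref{eq-goal}). \eproof

\begin{corollary}\label{cor-ker}
Let $Q$ be a surjection from an ${\cal L}_1$-space $F$ onto a Banach space $E$.
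\begin{itemize}
\item[(i)] If $E=T$, or if $E=L(\log L)^\alpha$ with $0\le\alpha<\frac12$, then
$\ker Q$ is a GT-space.
\item[(ii)] If $F=\ell^1$ and $E=T$, then $\ker Q$ is not an ${\cal L}_1$-space.
\end{itemize}
\end{corollary}

\bproof (i) follows from Corollaries \ref{cor-T} and \ref{cor-Z} together with
\cite[Theorem 3.1]{KP}.

(ii) Since $T$ is reflexive, $\ker Q$ is complemented in its second dual
\cite[Proposition 2.3]{KP}. If it were an ${\cal L}_1$-space, it would be isomorphic to
a complemented subspace of an $L^1$-space \cite{LP}. It is separable and infinite
dimensional, and it has the Radon-Nikodym property. So it would be isomorphic to
$\ell^1$ by the theorem of Lewis and Stegall \cite{LS}. By Proposition \ref{prop-lift},
the unit vector basis of $T$ would then be the image of a weakly null sequence in
$\ell^1$. This contradicts Schur's theorem. \eproof

Recall that a Banach space $X$ has the Dunford-Pettis property if and only if
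$x_n^*(x_n)\to0$ for all weakly null sequences $(x_n)$ in $X$ and $(x_n^*)$ in $X^*$.

\begin{theorem}\label{thm-DP}
Let $Y$ have the Dunford-Pettis property and let $X$ be the kernel of a surjection from
$Y$ onto $c_0$. Then $X$ has the Dunford-Pettis property. In particular this holds for
$Y=L^1$.
\end{theorem}

\bproof Let $(x_n)\subset X$ and $(x_n^*)\subset X^*$ be weakly null. We have
$X^*=Y^*/X^\perp$, and $X^\perp$ is isomorphic to $\ell^1$. By Proposition
\ref{prop-lift} the $x_n^*$ have extensions $y_n^*$ which form a weakly null sequence in
$Y^*$. Hence $x_n^*(x_n)=y_n^*(x_n)\to0$. \eproof

\bremark Theorem \ref{thm-T} uses uniform convexity, whereas Theorem \ref{thm-Lor} needs
only type. We do not know whether $\Ext(X,T^*)=0$ for every Banach space $X$ of
non-trivial type.

\end{document}
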